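\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{hyperref}

\newcommand{\G}{\mathbb{G}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ep}{\varepsilon}
\newcommand{\der}{\partial}
\newcommand{\sm}{\setminus}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\rank}{rank}

\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Pro}[The]{Proposition}
\newtheorem{Cor}[The]{Corollary}
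\theoremstyle{definition}
\newtheorem{Def}[The]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[The area formula under optimal regularity]
{The area formula in homogeneous groups under optimal regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 28A75. Secondary 53C17, 22E30.}
\keywords{homogeneous group, area formula, spherical measure, submanifolds,
characteristic set}

\begin{abstract}
We prove the area formula for the spherical measure and the Hausdorff measure of
submanifolds of any dimension and degree in any homogeneous group. We determine the
exact H\"older regularity that it requires, as a function of dimension, degree and
step. The formula holds at the critical exponent, and below it there are submanifolds
of Carnot groups whose Hausdorff dimension exceeds their degree. In particular, the
optimal exponent for all $n$-dimensional submanifolds in all groups of step $\iota$ is
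$n\iota/(n+\iota-1)$. We also show that at every point of maximum degree of every
$C^1$ submanifold the blow-up exists and is a homogeneous subgroup. The results extend
to equiregular sub-Riemannian manifolds.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Computing the area of a smooth submanifold is one of the first problems of geometric
measure theory in a homogeneous group $\G$. The Hausdorff dimension of a submanifold
$\Sigma\subset\G$ is usually larger than its topological dimension $n$, so the area
formula for Lipschitz mappings is of no help. Gromov \cite[Section 0.6.B]{Gro} gave a
formula for this dimension in the smooth case. In the terminology of Magnani and
Vittone \cite{MV}, each point $p\in\Sigma$ has an integer \emph{pointwise degree}
$d_\Sigma(p)$, and Gromov's number is the \emph{degree} $N=\max d_\Sigma$. The natural
candidate for the area is the \emph{intrinsic measure} $\mu_\Sigma$ of \cite{MV},
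which is given by an explicit integral (Section~\ref{s:notions}).

To compare $\mu_\Sigma$ with the spherical measure $\cS^N_0$, one splits $\Sigma$ into
its set of points of maximum degree and its \emph{characteristic set},
\[
\cM_\Sigma=\{p\in\Sigma: d_\Sigma(p)=N\},\qquad
\cC_\Sigma=\{p\in\Sigma: d_\Sigma(p)<N\}.
\]
Two problems arise. The first is to find the blow-up of $\Sigma$ at points of
$\cM_\Sigma$. The second is to prove the \emph{negligibility condition}
\begin{equation}\label{e:negl}
\cS^N_0(\cC_\Sigma)=0.
\end{equation}

The blow-up was obtained in \cite{MV} for $C^{1,1}$ submanifolds. It is the
\emph{homogeneous tangent space} $A_p\Sigma$. For $C^1$ submanifolds, Magnani
\cite{Mag19} obtained the blow-up and computed the Federer density
$\theta^N(\mu_\Sigma,p)$ under two assumptions. The point $p$ has to be
\emph{algebraically regular}, which means that $A_p\Sigma$ is a subgroup. In addition,
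$p$ has to be horizontal or transversal, or $\Sigma$ has to be a curve, or $\G$ has to
have step two. Recently Corni, Essebei and Magnani \cite{CEM} settled the remaining
cases in the Engel group. Our first result removes all of these assumptions.

\begin{The}[Upper blow-up theorem]\label{t:upper}
Let $\Sigma$ be a $C^1$ submanifold of degree $N$ in a homogeneous group $\G$ with
homogeneous distance $d$. Then every $p\in\cM_\Sigma$ is algebraically regular, and
\[
\theta^N(\mu_\Sigma,p)=\beta_d(A_p\Sigma),\qquad
\fs^N(\mu_\Sigma,p)=\beta^*_d(A_p\Sigma).
\]
\end{The}

Here $\theta^N$ and $\fs^N$ are the Federer densities associated with $\cS_0^N$ and
with the Hausdorff measure $\cH^N_0$. The \emph{spherical factor} $\beta_d$ and its
isodiametric analogue $\beta_d^*$ are defined in \eqref{e:beta}. By
Theorem~\ref{t:upper}, the area formula for a $C^1$ submanifold is equivalent to
\eqref{e:negl}, see Corollary~\ref{c:equiv}.

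Condition \eqref{e:negl} is known for $C^1$ hypersurfaces \cite{Bal,Mag06}, and more
generally for $C^1$ transversal submanifolds \cite{MTV}. It is also known for $C^1$
curves \cite{KM} and for $C^{1,1}$ submanifolds of stratified groups of step two
\cite{Mag10}. In the Engel group it is known for $C^{1,\alpha}$ surfaces of degree
$N\in\{3,4\}$ when $\alpha>(N-2)/N$, see \cite{LM,CEM}. Korte and Magnani
\cite[Section 1]{KM} record the general case as an open question, pointing out that
the required regularity is to be determined and depends on dimension and step.

We answer this question. To have a single scale of regularity, we write
\[
\sC^1=C^1,\qquad \sC^s=C^{k,\alpha}\quad\text{if } s=k+\alpha,\
k\in\{1,2,\ldots\},\ 0<\alpha\le1,
\]
where H\"older conditions are local. For instance $\sC^2=C^{1,1}$. The degree of an
$n$-dimensional submanifold in a group of step $\iota$ satisfies $n\le N\le n\iota$.
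For integers in this range we set $w=\min\{\iota,N-n+1\}$ and define the
\emph{critical exponent}
\begin{equation}\label{e:kappa}
\kappa(n,N,\iota)=\max_{1\le j\le n}\ \frac{jw}{\max\{j+w-1,\ N-(n-j)w\}}.
\end{equation}
Since $N\le nw$, the term with $j=1$ equals one, so $\kappa\ge1$. When
$N\le n+\iota-1$ the definition reduces to $\kappa=n(N-n+1)/N$.

\begin{The}[Area formula]\label{t:area}
Let $\G$ be a homogeneous group of step $\iota$ with any homogeneous distance $d$. Let
$\Sigma\subset\G$ be an $n$-dimensional submanifold of degree $N$ and of class
$\sC^s$, where $s\ge\kappa(n,N,\iota)$. Then $\cS^N_0(\cC_\Sigma)=0$, and for every
Borel set $B\subset\Sigma$ we have
\begin{equation}\label{e:area}
\mu_\Sigma(B)=\int_B\beta_d(A_p\Sigma)\,d\cS^N_0(p)
=\int_B\beta^*_d(A_p\Sigma)\,d\cH^N_0(p).
\end{equation}
In particular, $\Sigma$ has Hausdorff dimension $N$.
\end{The}

The exponent is optimal for every triple $(n,N,\iota)$. Below it, even the formula for
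the dimension fails.

\begin{The}[Sharpness]\label{t:sharp}
Let $n\le N\le n\iota$ and $1\le s<\kappa(n,N,\iota)$. There exist a Carnot group of
step $\iota$ and an $n$-dimensional submanifold $\Sigma$ of this group, of class
$\sC^s$ and degree $N$, such that $\cC_\Sigma$ has Hausdorff dimension strictly larger
than $N$. In particular, both \eqref{e:negl} and \eqref{e:area} fail.
\end{The}

The quotient $jw/(j+w-1)$ is nondecreasing in $j$ and in $w$. Hence
$\kappa\le n\iota/(n+\iota-1)$, with equality for $N=n+\iota-1$. This gives a
statement that does not involve the degree.

\begin{Cor}\label{c:main}
Let $s\ge1$. The area formula \eqref{e:area} holds for all $n$-dimensional $\sC^s$
submanifolds of all homogeneous groups of step $\iota$ if and only if
\[
s\ge\frac{n\iota}{n+\iota-1}.
\]
\end{Cor}

Thus the area formula holds for every submanifold of class $C^{\min\{n,\iota\}}$, and
in particular for every smooth submanifold. The class $C^{1,1}$ is sufficient exactly
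when $(n-2)(\iota-2)\le2$. This includes all two-dimensional surfaces in all groups,
whereas in step five there is a three-dimensional counterexample of class $C^2$. For
curves and for horizontal submanifolds, where $N=n$, we have $\kappa=1$. For surfaces
of degree three and four in the Engel group we have $\kappa=4/3$ and $\kappa=3/2$,
which are the endpoints excluded in \cite{CEM}. The optimality refers to the class of
all groups of a given step. In a particular group less regularity may suffice, as it
does for transversal submanifolds by \cite{MTV,Mag19}.

Let us describe the proofs. At a point of maximum degree, the tangent planes of the
dilated submanifolds converge uniformly to a left invariant distribution. Gronwall's
inequality then gives both the blow-up and the involutivity of this distribution. For
the characteristic set, we join each of its points to a finite set of controlled
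cardinality by a short chain of curves in $\Sigma$. When $s\le2$ the finite set is a
piece of a lattice. When $s>2$ the curves have to stay in a region where the degree is
almost as low as at their starting point. We construct them in a semialgebraic model of
this region, moving at each step to a subset of smaller dimension.

Three ideas are borrowed from the theory of Sard's theorem. The use of Taylor
polynomials together with covering bounds for semialgebraic sets is due to Yomdin
\cite{Yom,YC}. The treatment of the endpoint through Lebesgue density points follows
Bates \cite{Bat} and Moreira \cite{Mor}. The counterexamples use mappings of rank one
of the type introduced by Kaufman \cite{Kau}.

Since the group operation plays a small role in these arguments,
Theorems~\ref{t:upper} and~\ref{t:area} extend to equiregular sub-Riemannian manifolds
(Theorem~\ref{t:manifold}). Earlier results in that setting concern strongly
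equiregular submanifolds \cite{GJ} and hypersurfaces \cite{DM}.

\section{Basic notions}\label{s:notions}

\subsection{Homogeneous groups}
We follow the conventions of \cite{Mag19}. A homogeneous group of step $\iota$ is a
graded Lie algebra $\G=H^1\oplus\cdots\oplus H^\iota$, with $H^1$ and $H^\iota$
nonzero, equipped with the Baker--Campbell--Hausdorff product and with the linear
dilations $\delta_r$ that multiply $H^j$ by $r^j$. It is a Carnot group if $H^1$
generates the Lie algebra. We fix a scalar product on $\G$, with norm $|\cdot|$, that
makes the layers orthogonal. The corresponding left invariant Riemannian metric is $g$.

A \emph{graded basis} is an orthonormal basis $(e_1,\ldots,e_q)$ with $e_i\in H^{d_i}$
and $d_1\le\cdots\le d_q$. We denote by $X_i$ the left invariant vector field with
$X_i(0)=e_i$, and by $(\xi_1,\ldots,\xi_q)$ the dual coframe. We have
$(\delta_r)_*X_i=r^{d_i}X_i$.

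A \emph{homogeneous distance} $d$ is a continuous left invariant distance with
$d(\delta_rx,\delta_ry)=r\,d(x,y)$. By homogeneity, $d(0,x)$ is comparable to
$\max_i|x_i|^{1/d_i}$. The closed ball $\B(x,r)$ has diameter $2r$, because
$d(-v,v)=2d(0,v)$ for $v\in H^1$.

\begin{Lem}\label{l:curve}
For every $c>0$ there is $C>0$ with the following property. If $r>0$ and
$\gamma:[0,1]\to\G$ is a Euclidean Lipschitz curve with
$\int_0^1|\xi_i(\dot\gamma)|\le c\,r^{d_i}$ for all $i$, then
$d(\gamma(0),\gamma(1))\le Cr$.
\end{Lem}

\begin{proof}
The curve $\delta_{1/r}(\gamma(0)^{-1}\gamma)$ starts at the origin and has $g$-length
at most $qc$. Since $g$ is complete, it ends in a compact set that depends only on $c$.
\end{proof}

\subsection{Degree, homogeneous tangent space and intrinsic measure}
For $I=\{i_1<\cdots<i_n\}$ we set $X_I=X_{i_1}\wedge\cdots\wedge X_{i_n}$,
$\xi_I=\xi_{i_1}\wedge\cdots\wedge\xi_{i_n}$ and $\deg I=d_{i_1}+\cdots+d_{i_n}$. We
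denote by $\pi_D$ the orthogonal projection of $\Lambda_n(T_p\G)$ onto the span of the
$X_I(p)$ with $\deg I=D$. It does not depend on the graded basis.

Throughout, $\Sigma\subset\G$ is an embedded $C^1$ submanifold of dimension $n\ge1$,
and $\tau_\Sigma(p)$ is any nonzero element of $\Lambda_n(T_p\Sigma)$. The pointwise
degree is
\[
d_\Sigma(p)=\max\{D:\pi_D(\tau_\Sigma(p))\ne0\}
=\max\{\deg I:\xi_I(\tau_\Sigma(p))\neq0\}.
\]
It is lower semicontinuous, so $\cM_\Sigma$ is open in $\Sigma$. If $D=d_\Sigma(p)$,
the homogeneous tangent space at $p$ is
\[
A_p\Sigma=\Big\{\sum_i v_ie_i:\
\Big(\sum_iv_iX_i(p)\Big)\wedge\pi_D(\tau_\Sigma(p))=0\Big\}.
\]
If $\Sigma$ has degree $N$, its intrinsic measure is given in any chart $\Phi$ by
\begin{equation}\label{e:mu}
\mu_\Sigma(\Phi(E))=\int_E\|\pi_N(\der_1\Phi\wedge\cdots\wedge\der_n\Phi)\|_g\,dy.
\end{equation}
In particular $\mu_\Sigma(\cC_\Sigma)=0$ and $\mu_\Sigma(\cM_\Sigma)>0$.

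\subsection{Measure theoretic area formula}
The measures $\cS^a_0$ and $\cH^a_0$ are given by Carath\'eodory's construction with
gauge $(\diam S/2)^a$, using closed balls and closed sets respectively. They have the
same null sets. For a measure $\mu$ without atoms, consider
\[
\inf_{\ep>0}\ \sup\Big\{\frac{\mu(S)}{(\diam S/2)^a}:\
p\in S\in\cF,\ 0<\diam S<\ep\Big\}.
\]
This is the Federer density $\theta^a(\mu,p)$ when $\cF$ is the family of closed
balls, and $\fs^a(\mu,p)$ when $\cF$ is the family of closed sets. We use the following
case of the measure theoretic area formulas of \cite{Mag15}, which rest on
\cite[2.10.17, 2.10.18]{Fed}.

\begin{The}[\cite{Mag15}]\label{t:federer}
Consider a metric space in which the diameter of the open ball $B(x,r)$ is a positive
continuous function of $r>0$, for every $x$. Let $\mu$ be a finite Borel regular measure
without atoms. Then $\theta^a(\mu,\cdot)$ is a Borel function, and
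$\mu(B)=\int_B\theta^a(\mu,\cdot)\,d\cS^a_0$ for every Borel set $B$ on which it is
positive and finite. The same holds with $\fs^a$ and $\cH_0^a$ in place of $\theta^a$
and $\cS^a_0$.
\end{The}

Let $\cH^n_{|\cdot|}$ be the usual Euclidean Hausdorff measure. For an $n$-dimensional
subspace $A\subset\G$ we set
\begin{equation}\label{e:beta}
\begin{split}
\beta_d(A)&=\max\{\cH^n_{|\cdot|}(A\cap\B(z,1)):\ d(0,z)\le1\},\\
\beta_d^*(A)&=\sup\{\cH^n_{|\cdot|}(S):\ S\subset A\text{ compact},\
0\in S,\ \diam S\le2\}.
\end{split}
\end{equation}
Both numbers lie between two positive constants independent of $A$.

\section{Special frames around points of submanifolds}

The next lemma is a variant of the adapted frames of \cite[Section 3]{MV}. Its second
item records what the bound $d_\Sigma\le N$ implies near a point of lower degree. Recall
that $w=\min\{\iota,N-n+1\}$.

\begin{Lem}\label{l:frame}
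Let $\Sigma$ have degree $N$, let $p\in\Sigma$, and set $D=d_\Sigma(p)$ and $m=N-D$.
Choose $I=\{i_1<\cdots<i_n\}$ with $\deg I=D$ and $\xi_I(\tau_\Sigma(p))\ne0$, and set
\[
b_a=d_{i_a},\qquad u_a=\min\{b_a+m,w\},\qquad a=1,\ldots,n.
\]
On a neighborhood of $p$ in $\Sigma$ there is a unique tangent frame of the form
\[
Y_a=X_{i_a}+\sum_{l\notin I}f_a^lX_l,\qquad a=1,\ldots,n.
\]
The functions $f_a^l$ are continuous, and the following hold.
\begin{enumerate}
\item $1\le b_1\le\cdots\le b_n\le w$ and $b_1+\cdots+b_n=D$.
\item If $d_l>u_a$, then $f_a^l$ vanishes identically.
\item If $d_l>b_a$, then $f_a^l$ vanishes at all points of degree $D$.
\item $A_p\Sigma$ is spanned by the $n$ vectors
$e_{i_a}+\sum_{l\notin I,\,d_l=b_a}f_a^l(p)e_l$.
\end{enumerate}
\end{Lem}

\begin{proof}
Near $p$ the forms $\xi_{i_1},\ldots,\xi_{i_n}$ restrict to a coframe of $\Sigma$, and
$(Y_a)$ is the dual frame. If a set $J$ of $n$ indices has $\deg J\le N$, then
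$d_l\le w$ for all $l\in J$. This gives (1). For $J=(I\sm\{i_a\})\cup\{l\}$ we have
$\xi_J(Y_1\wedge\cdots\wedge Y_n)=\pm f_a^l$. Hence $f_a^l(x)\ne0$ implies
\[
\deg J=D-b_a+d_l\le d_\Sigma(x)\le N,
\]
which gives (2) and (3). By (3), $Y_a(p)$ has no component of degree larger than $b_a$.
Therefore $\pi_D(Y_1\wedge\cdots\wedge Y_n)(p)$ is the wedge product of the components
of degree $b_a$ of the vectors $Y_a(p)$, and (4) follows.
\end{proof}

By (4), we may choose the graded basis so that $n$ of its elements span $A_p\Sigma$.
Then $\pi_D(\tau_\Sigma(p))$ is a multiple of a single $X_I(p)$, so $I$ is the set of
indices of these elements, and
\begin{equation}\label{e:adapted}
A_p\Sigma=\spn\{e_i:i\in I\},\qquad f_a^l(p)=0\quad\text{if }d_l=b_a.
\end{equation}

\section{Blow-up at points of maximum degree}

\begin{The}[Blow-up]\label{t:blowup}
Let $\Sigma$ be a $C^1$ submanifold of degree $N$ and let $p\in\cM_\Sigma$. Then
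$A=A_p\Sigma$ is a homogeneous subgroup, and for every $h\in C_c(\G)$ we have
\begin{equation}\label{e:weak}
\lim_{r\to0^+}r^{-N}\int h\big(\delta_{1/r}(p^{-1}x)\big)\,d\mu_\Sigma(x)
=\int_Ah\,d\cH^n_{|\cdot|}.
\end{equation}
\end{The}

\begin{proof}
By left invariance we may assume that $p=0$. We choose a graded basis satisfying
\eqref{e:adapted}. Since $\xi_i=dx_i$ at the origin, $\Sigma$ coincides near the origin
with the image of $\Phi(y)=y+\phi(y)$, where $\phi:U\to A^\perp$ is of class $C^1$, $U$
is a neighborhood of $0$ in $A$, and $\phi(0)=0$. We replace $\Sigma$ by this graph,
with $U$ so small that the frame of Lemma~\ref{l:frame} is defined on it. Then
$\Sigma_r=\delta_{1/r}\Sigma$ is the graph of
$\phi_r=\delta_{1/r}\circ\phi\circ\delta_r$ over $\delta_{1/r}U$.

Here $m=0$, so $u_a=b_a$. By Lemma~\ref{l:frame}(2), the tangent space of $\Sigma_r$ at
$x$ is spanned by the vectors
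\begin{equation}\label{e:Yr}
Y_a^r(x)=X_{i_a}(x)+\sum_{l\notin I,\ d_l\le b_a}r^{b_a-d_l}f_a^l(\delta_rx)X_l(x).
\end{equation}
The terms with $d_l<b_a$ contain a positive power of $r$. For those with $d_l=b_a$ we
have $f_a^l(0)=0$. Thus
\begin{equation}\label{e:planes}
\sup\{|Y_a^r(x)-X_{i_a}(x)|:\ x\in\Sigma_r,\ |x|\le1\}\to0\quad\text{as }r\to0^+.
\end{equation}

Let $\cA(x)=\spn\{X_i(x):i\in I\}$. Since $\cA(0)=A$, there is $0<\ep<1/2$ such that
for $|x|\le2\ep$ the plane $\cA(x)$ is the graph of a linear map $L(x):A\to A^\perp$,
depending smoothly on $x$, with $\|L(x)\|\le1/2$. By \eqref{e:planes}, there is
$\omega(r)\to0$ such that
\begin{equation}\label{e:ode}
\|D\phi_r(y)-L(y+\phi_r(y))\|\le\omega(r)
\quad\text{whenever }|y+\phi_r(y)|\le2\ep.
\end{equation}
Take $r$ so small that $\omega(r)\le1/4$ and $\phi_r$ is defined on
$K=\{y\in A:|y|\le\ep\}$. Along a segment in $K$ issuing from $0$, as long as
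$|y+\phi_r(y)|\le2\ep$ we have $|\phi_r(y)|\le3|y|/4$, and hence
$|y+\phi_r(y)|\le7\ep/4$. By continuity, \eqref{e:ode} applies at every point of $K$.

Let $v\in K$. The one-parameter subgroup $t\mapsto tv$ is an integral curve of the left
invariant field with value $v$ at the origin. So $v\in\cA(tv)$, that is, $L(tv)v=0$ for
$0\le t\le1$. By \eqref{e:ode}, the function $z(t)=\phi_r(tv)$ satisfies $z(0)=0$ and
\[
|z'(t)|\le|L(tv+z(t))v-L(tv)v|+\omega(r)\le C|z(t)|+\omega(r).
\]
Gronwall's inequality shows that $\phi_r\to0$ uniformly on $K$. Using \eqref{e:ode}
again, $D\phi_r\to L$ uniformly on $K$, and therefore $L=0$ on $K$. This means that the
smooth fields $X_i$, $i\in I$, are tangent to $A$ near the origin. Their brackets are
then tangent to $A$ as well. Hence $A$ is a subalgebra, and so a homogeneous subgroup.

The identity $\phi_r\circ\delta_R=\delta_R\circ\phi_{rR}$ shows that $\phi_r\to0$
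uniformly on every bounded subset of $A$. Let $J$ be the integrand in \eqref{e:mu} for
the chart $\Phi$. It is continuous. Moreover $J(0)=1$, because $\der_a\Phi(0)=Y_a(0)$
and $\pi_N(Y_1\wedge\cdots\wedge Y_n)(0)=X_I(0)$. Since the restriction of $\delta_r$
to $A$ has determinant $r^N$, the expression under the limit in \eqref{e:weak} equals
\[
\int_{\delta_{1/r}U}h(y+\phi_r(y))\,J(\delta_ry)\,dy.
\]
As $|y|\le|y+\phi_r(y)|$, these integrands vanish outside a fixed bounded set. They
converge uniformly to $h(y)$, which proves \eqref{e:weak}.
\end{proof}

\section{Proof of the upper blow-up theorem}

\begin{proof}[Proof of Theorem~\ref{t:upper}]
Algebraic regularity is part of Theorem~\ref{t:blowup}. Assume that $p=0$, and set
$\mu_r(S)=r^{-N}\mu_\Sigma(\delta_rS)$ and $\mu_0=\cH^n_{|\cdot|}\res A_p\Sigma$. We
treat the two densities together, denoting either of them by $\Theta$. For $\theta^N$,
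let $\cF_1$ be the family of closed balls of radius one that contain $0$. For $\fs^N$,
let $\cF_1$ be the family of compact sets of diameter at most two that contain $0$. In
both cases $\cF_1$ is compact in the Hausdorff distance, and we must prove that
$\Theta=\sup_{S\in\cF_1}\mu_0(S)$.

Choose sets $S_i\in\cF$ containing $0$, with $\diam S_i=2r_i\to0$ and
$r_i^{-N}\mu_\Sigma(S_i)\to\Theta$. A subsequence of $\delta_{1/r_i}S_i$ converges to
some $S\in\cF_1$. If $K$ is a compact neighborhood of $S$, then \eqref{e:weak} gives
$\Theta\le\limsup_i\mu_{r_i}(K)\le\mu_0(K)$. Letting $K$ shrink to $S$, we get
$\Theta\le\mu_0(S)$.

Conversely, fix $S\in\cF_1$ and $\ep>0$. Let $S'$ be the concentric closed ball of
radius $1+\ep$ in the first case, and the closed $\ep$-neighborhood of $S$ in the
second. Then $S$ lies in the interior of $S'$, and $0<\diam S'\le2+2\ep$. Testing the
density with the sets $\delta_rS'$ and using \eqref{e:weak}, we obtain
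\[
(1+\ep)^N\Theta\ge\liminf_{r\to0^+}\mu_r(S')\ge\mu_0(S).
\]
We conclude by letting $\ep\to0$.
\end{proof}

\begin{Cor}\label{c:equiv}
For every $C^1$ submanifold $\Sigma$ of degree $N$, formula \eqref{e:area} holds for
all Borel sets $B\subset\cM_\Sigma$. It holds for all Borel sets $B\subset\Sigma$ if
and only if $\cS_0^N(\cC_\Sigma)=0$.
\end{Cor}

\begin{proof}
Apply Theorems~\ref{t:upper} and~\ref{t:federer} to the relatively compact open subsets
of $\cM_\Sigma$. The second claim follows because $\mu_\Sigma(\cC_\Sigma)=0$, while
$\beta_d$ and $\beta_d^*$ are bounded below by a positive constant.
\end{proof}

\section{Coverings by chains of curves}\label{s:cover}

This section is Euclidean. Cubes are closed and have sides parallel to the axes, and
$CQ$ is the cube concentric with $Q$ whose side is $C$ times as long. We fix $s\ge1$,
an open ball $\Omega\subset\R^n$, a mapping $F$ from $\Omega$ to a Euclidean space, and
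vector fields on $\Omega$ of the triangular form
\begin{equation}\label{e:triang}
W_a=\der_a+\sum_{c>a}W_a^c\,\der_c,\qquad a=1,\ldots,n.
\end{equation}
We assume that $F$ and the $W_a$ are bounded and continuous. If $s=k+\alpha>1$, we also
assume that they have finite $C^{k-1,\alpha}(\Omega)$ norm. We set
\[
V_a(y)=\spn\{W_1(y),\ldots,W_a(y)\}.
\]
Constants in this section depend only on these data.

\begin{Def}
Let $t=(t_1,\ldots,t_n)$ and $\eta,C>0$. A \emph{$(t,\eta,C)$-chain} is a concatenation
of at most $2n$ Lipschitz curves contained in $\{y\in\Omega:|F(y)|\le C\eta\}$, each of
which, for some index $a$, is a.e.\ tangent to $V_a$ and has length at most $Ct_a$.
\end{Def}

\begin{The}[Covering theorem]\label{t:cover}
There is $C\geq1$ with the following property. Let $Q$ be a cube of side $\rho\le1$
with $CQ\subset\Omega$, and let $\rho\ge t_1\ge\cdots\ge t_n>0$. Then there is a set
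$Z\subset\Omega$ with
\[
\#Z\le C\prod_{a=1}^n\frac{\rho}{t_a}
\]
such that each point of $Q\cap F^{-1}(0)$ is joined to a point of $Z$ by a
$(t,\rho^{s-1},C)$-chain.
\end{The}

We first prove a version with no constraint on $F$.

\begin{Lem}\label{l:lattice}
There is $C_0\geq1$ with the following property. Let $Q$ be a cube of side $\rho$ with
$C_0Q\subset\Omega$, and let $0<t_a\le\rho$ for all $a$. Then there is a set
$Z\subset C_0Q$ with $\#Z\le(C_0+1)^n\prod_a(\rho/t_a)$ such that each point of $Q$ is
joined to a point of $Z$ by a concatenation of $n$ curves in $C_0Q$, the $a$-th of
which is tangent to $V_a$ and has length at most $C_0t_a$.
\end{Lem}

\begin{proof}
Let $C_0=2+2n\max_a\sup|W_a|$ and $Z=C_0Q\cap(t_1\Z\times\cdots\times t_n\Z)$. Starting
from a point of $Q$, for $a=1,\ldots,n$ in turn we follow an integral curve of $W_a$
until the coordinate $y_a$ belongs to $t_a\Z$. Such curves exist by Peano's theorem. By
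\eqref{e:triang}, the $a$-th step takes time less than $t_a$ and does not change
$y_1,\ldots,y_{a-1}$. The path cannot leave $C_0Q$, and it ends in $Z$.
\end{proof}

A semialgebraic subset of $\R^n$ has \emph{complexity at most $c$} if it is a Boolean
combination of at most $c$ sets defined by a polynomial inequality of degree at most
$c$. We need the following standard facts.
\begin{itemize}
\item[(S1)] Sets defined by first order formulas from semialgebraic sets are
semialgebraic. A semialgebraic family of nonempty sets has a semialgebraic selection.
A semialgebraic set has a finite partition into semialgebraic $C^1$ submanifolds,
compatible with finitely many given semialgebraic subsets, on each of which a given
semialgebraic map is continuous. For a nonempty semialgebraic set $S$ we have
$\dim(\overline S\sm S)<\dim S$. See \cite[Chapters 2--4, 6, 7]{vdD}.
\item[(S2)] In (S1), the number and the complexity of the resulting sets are bounded
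in terms of the ambient dimension and the complexity of the data. Indeed the
constructions can be performed in semialgebraic families, and the sets of complexity at
most $c$ form finitely many such families.
\item[(S3)] Let $0<t'\le t$. A semialgebraic set of dimension at most $e$ and
complexity at most $c$, contained in a cube of side $t$, can be covered by at most
$C(n,c)(t/t')^e$ cubes of side $t'$. See \cite[Chapter 5]{YC}.
\end{itemize}

\begin{Lem}\label{l:descent}
Let $1\le a\le n$. Let $S$ be a compact semialgebraic set of dimension at most $n-a+1$
and complexity at most $c$, contained in a cube of side $t$. Let $\widetilde V$ be the
distribution spanned by $a$ everywhere independent polynomial vector fields of degree
at most $c$. Then there is a compact semialgebraic set $S'\subset S$, of dimension at
most $n-a$ and complexity at most $C(n,c)$, such that each point of $S$ is joined to a
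point of $S'$ by a Lipschitz curve in $S$, tangent to $\widetilde V$, of length at most
$\sqrt n\,t$.
\end{Lem}

\begin{proof}
Set $e=n-a+1$ and partition $S$ into semialgebraic $C^1$ submanifolds. Let $M$ be one
of dimension $e$. Since $e+a>n$, for each $y\in M$ the space $T_yM\cap\widetilde V(y)$
is nonzero. It therefore contains a vector $v(y)$ with
\[
\max_i|v_i(y)|=\max_iv_i(y)=1.
\]
We choose $v$ semialgebraic. We then partition $M$ into semialgebraic $C^1$
submanifolds, on each of which $v$ is continuous and has a coordinate identically equal
to one. The pieces $M'$ of dimension $e$ are open in $M$, so $v$ is tangent to them.

Let $S'$ be the closure of the union of all pieces of dimension less than $e$, from
either partition, and of all the sets $\overline{M'}\sm M'$. By (S1) and (S2) it has
the required dimension and complexity. A point of $S\sm S'$ belongs to some $M'$.
Consider a maximal forward integral curve of $v$ in $M'$ starting from this point. One
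of its coordinates increases at unit speed, so it exists for a time at most $t$. Its
speed is at most $\sqrt n$, so it has a limit at the final time. By maximality the
limit is not in $M'$, hence it is in $S'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:cover}]
We may assume that $F$ vanishes somewhere in $Q$. If $s\le2$, then
$|F|\le C\rho^{s-1}$ on $C_0Q$, and Lemma~\ref{l:lattice} gives the claim. Let $s>2$,
so that $F$ and the $W_a$ are Lipschitz.

\emph{Step 1. A polynomial model.}
Let $P$ and $\widetilde W_a$ be the Taylor polynomials of order $k-1$ of $F$ and $W_a$
at the center of $Q$. The fields $\widetilde W_a$ have the form \eqref{e:triang}, and
\begin{equation}\label{e:taylor}
|F-P|+\sum_a|W_a-\widetilde W_a|\le C_1\rho^{s-1}\quad\text{on }Q.
\end{equation}
The set $S_0=\{y\in Q:|P(y)|\le C_1\rho^{s-1}\}$ is compact and semialgebraic, of
bounded complexity. It contains $Q\cap F^{-1}(0)$, and $|F|\le2C_1\rho^{s-1}$ on $S_0$.
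Set $\widetilde V_a=\spn\{\widetilde W_1,\ldots,\widetilde W_a\}$, $t_0=\rho$ and
$\sigma=\rho^s$. Let $j\in\{0,\ldots,n\}$ be the largest index with $t_j\ge\sigma$.

For $a=0,\ldots,j$ we construct a family $\cP_a$ of compact semialgebraic subsets of
$S_0$, each of bounded complexity, of dimension at most $n-a$, and contained in a cube
of side $t_a$. We start with $\cP_0=\{S_0\}$. Given $\cP_{a-1}$, we use (S3) to cover
each of its members by at most $C(t_{a-1}/t_a)^{n-a+1}$ cubes of side $t_a$. We apply
Lemma~\ref{l:descent}, with $\widetilde V=\widetilde V_a$, to the intersection of the
member with each of these cubes. The resulting sets $S'$ form $\cP_a$. By induction,
\[
\#\cP_a\le C\Big(\frac\rho{t_a}\Big)^{n-a}\prod_{c\le a}\frac{\rho}{t_c}.
\]
Using (S3) once more, we cover the union of $\cP_j$ by a family $\mathcal Q$ of cubes
of side $\sigma$, all meeting $S_0$, with
\begin{equation}\label{e:countQ}
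\#\mathcal Q\le C\Big(\frac\rho\sigma\Big)^{n-j}\prod_{a\le j}\frac{\rho}{t_a}.
\end{equation}
By construction, each $y\in S_0$ is joined to a point of some $Q'\in\mathcal Q$ by a
Lipschitz curve $\widetilde\gamma:[0,1]\to S_0$ made of $j$ pieces. The $a$-th piece is
tangent to $\widetilde V_a$ and has length at most $\sqrt n\,t_a$.

\emph{Step 2. Return to the original fields.}
Write $\widetilde\gamma'=\sum_ch_c\widetilde W_c(\widetilde\gamma)$. On the $a$-th
piece we have $h_c=0$ for $c>a$. The matrix of the fields $\widetilde W_c$ is
triangular, with unit diagonal and entries bounded on $Q$. Hence
$|h|\le C|\widetilde\gamma'|$ and $\int_0^1|h|\le C\rho$. Let $\gamma$ solve
\[
\gamma'=\sum_ch_cW_c(\gamma),\qquad\gamma(0)=y.
\]
It has length at most $C\rho$, so it stays in $\Omega$ if the constant in the statement
is large enough. Its $a$-th piece is tangent to $V_a$ and has length at most $Ct_a$. By
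\eqref{e:taylor},
\[
|\gamma'-\widetilde\gamma'|\le C|h|\big(|\gamma-\widetilde\gamma|+\rho^{s-1}\big).
\]
Gronwall's inequality gives $|\gamma-\widetilde\gamma|\le C\rho^s=C\sigma$. Since $F$
is Lipschitz, it follows that $|F|\le C\rho^{s-1}$ along $\gamma$. Moreover
$\gamma(1)\in C_2Q'$ for a constant $C_2\geq1$.

\emph{Step 3. Scales below $\sigma$.}
For each $Q'\in\mathcal Q$ we apply Lemma~\ref{l:lattice} to the cube $C_2Q'$ and the
numbers $\min\{t_a,\sigma\}$. We get a set $Z_{Q'}$ of at most
$C\prod_{a>j}(\sigma/t_a)$ points. As $Q'$ meets $S_0$, we have $|F|\le C\rho^{s-1}$ on
$C_0C_2Q'$. So $\gamma$, followed by the curves of Lemma~\ref{l:lattice}, is a
$(t,\rho^{s-1},C)$-chain from $y$ to a point of $Z_{Q'}$. By \eqref{e:countQ}, the
union $Z$ of the sets $Z_{Q'}$ has at most $C\prod_a(\rho/t_a)$ points.
\end{proof}

\section{Negligibility and the area formula}\label{s:negl}

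\subsection{The size of the set of points of a given degree}
For $s\ge1$, $\tau>0$ and integers $b_a,u_a$ as in Lemma~\ref{l:frame}, we define
\begin{equation}\label{e:Delta}
\tau_a=\max\{\tau,\ b_a,\ u_a-(s-1)\tau\},\qquad
\Delta(\tau)=\sum_{a=1}^n\tau_a.
\end{equation}
The sequences $b_a$, $u_a$ and $\tau_a$ are nondecreasing, and $\Delta(\tau)\ge D$.

\begin{Pro}\label{p:size}
Let $\Sigma$ be of class $\sC^s$ and degree $N$. Let $p$, $D$, $b_a$, $u_a$ be as in
Lemma~\ref{l:frame}, and let $\Delta=\Delta(\tau)$ for some $\tau>0$. Then $p$ has a
neighborhood $O$ in $\Sigma$ such that
\[
\cS_0^\Delta(\{x\in O:d_\Sigma(x)=D\})<\infty.
\]
If $\Delta>D$, this measure is zero.
\end{Pro}

\begin{proof}
Choose a $\sC^s$ chart $\Phi$ of $\Sigma$ with $\Phi(0)=p$ and $\der_a\Phi(0)=Y_a(p)$.
The functions $\xi_l(\der_c\Phi)$ are continuous, and of class $C^{k-1,\alpha}$ if
$s=k+\alpha>1$. Inverting the matrix $(\xi_{i_a}(\der_c\Phi))$, we see that the
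functions $f_a^l\circ\Phi$ and the pulled back fields $\Phi^*Y_a$ have the same
regularity. Since $\Phi^*Y_a(0)=\der_a$, Gaussian elimination near the origin produces
fields $W_a$ of the form \eqref{e:triang}, again with this regularity, such that
\[
V_a=\spn\{W_1,\ldots,W_a\}=\spn\{\Phi^*Y_1,\ldots,\Phi^*Y_a\}\quad\text{for all }a.
\]
Let $F$ be the mapping whose components are all the $f_a^l\circ\Phi$ with $d_l>b_a$. On
a small ball $\Omega$ centered at the origin we are in the setting of
Section~\ref{s:cover}. Let $\Omega'$ be the concentric ball of half the radius, and set
\[
O=\Phi(\Omega'),\qquad E=\{y\in\Omega':d_\Sigma(\Phi(y))=D\}.
\]
The set $E$ is Borel, and $F=0$ on $E$ by Lemma~\ref{l:frame}(3).

\emph{Step 1. Chains join nearby points.}
If $v\in V_a(y)$, then $d\Phi(v)$ is a linear combination of $Y_1,\ldots,Y_a$ with
coefficients bounded by $C|v|$. By the definition of $F$ and Lemma~\ref{l:frame}(2),
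\[
|\xi_l(d\Phi(v))|\le
\begin{cases}
C|v|&\text{if }d_l\le b_a,\\
C|F(y)|\,|v|&\text{if }b_a<d_l\le u_a,\\
0&\text{if }d_l>u_a.
\end{cases}
\]
Suppose that $0<r\le1$ and
\begin{equation}\label{e:times}
t_a\le r^{b_a},\qquad \eta\,t_a\le r^{u_a}\qquad\text{for all }a.
\end{equation}
Then every $(t,\eta,C)$-chain $\gamma$ satisfies
$\int|\xi_l((\Phi\circ\gamma)')|\le C'r^{d_l}$ for all $l$. By Lemma~\ref{l:curve}, the
endpoints of $\Phi\circ\gamma$ are at distance at most $C''r$, where $C''$ does not
depend on $t$, $\eta$ or $r$.

\emph{Step 2. Comparison with Lebesgue measure.}
Let $Q$ be a sufficiently small cube that meets $E$, and let $\rho$ be its side. Define
$r$ by $\rho=r^\tau$, and take $t_a=r^{\tau_a}$ and $\eta=\rho^{s-1}$. By
\eqref{e:Delta} we have $\rho\ge t_1\ge\cdots\ge t_n$, and \eqref{e:times} holds.
Theorem~\ref{t:cover} and Step~1 show that $\Phi(E\cap Q)$ is covered by at most
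$C\rho^nr^{-\Delta}$ balls of radius $Cr$. The sum of the $\Delta$-th powers of their
radii is at most $C\cL^n(Q)$. Lebesgue outer measure can be computed with coverings by
arbitrarily small cubes, so
\begin{equation}\label{e:abs}
\cS_0^\Delta(\Phi(E'))\le C\cL^n(E')\quad\text{for every }E'\subset E.
\end{equation}
This proves the first claim.

\emph{Step 3. Density points.}
Assume that $\Delta>D$. Let $E_0$ be the set of points of $E$ at which $E$ has Lebesgue
density one. We claim that
\begin{equation}\label{e:flat}
|F(z)|=o(|z-y|^{s-1})\quad\text{as }z\to y,\text{ for every }y\in E_0.
\end{equation}
For $s=1$ this is the continuity of $F$. Let $s=k+\alpha>1$. Every point of $E_0$ is a
density point of $E_0$. Hence, if a $C^1$ function vanishes on $E_0$, so does its
gradient. By induction, all derivatives of $F$ of order at most $k-1$ vanish on $E_0$.
Taylor's formula gives $|F(z)|\le C\dist(z,E_0)^{s-1}$, and
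$\dist(z,E_0)=o(|z-y|)$ at a density point $y$. This proves \eqref{e:flat}.

Fix $\Lambda>1$, and let $Q$ be a cube of side $\rho$ centered at $y\in E_0$. Define $r$
by $\rho=\Lambda r^\tau$, and set
\[
\eta=\Lambda^{-1}r^{(s-1)\tau}=\Lambda^{-s}\rho^{s-1},\qquad
t_a=\min\{\Lambda r^\tau,\ r^{b_a},\ \Lambda r^{u_a-(s-1)\tau}\}.
\]
Then $t_a\le\rho$ and \eqref{e:times} holds. Suppose that $\rho$ is small enough,
depending on $y$ and $\Lambda$. By \eqref{e:flat} we have $|F|\le\eta$ on $C_0Q$, so the
paths of Lemma~\ref{l:lattice} are $(t,\eta,C_0)$-chains. Moreover
$t_a\ge r^{\tau_a}$ for all $a$. Since $\Delta>D$, there is an index with
$\tau_a>b_a$, and for this index $t_a\ge\Lambda r^{\tau_a}$. Thus
$\prod_at_a\ge\Lambda r^\Delta$. By Lemma~\ref{l:lattice} and Step~1, $\Phi(Q)$ is
covered by at most $C\Lambda^{-1}\rho^nr^{-\Delta}$ balls of radius $Cr$, with $C$
independent of $\Lambda$ and $y$.

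By Vitali's theorem, $E$ is covered, up to a Lebesgue null set, by disjoint cubes of
this kind, contained in $\Omega$ and as small as we wish. The image of the null set is
$\cS_0^\Delta$-negligible by \eqref{e:abs}. Summing over the cubes, we obtain
$\cS_0^\Delta(\Phi(E))\le C\Lambda^{-1}\cL^n(\Omega)$. It remains to let
$\Lambda\to\infty$.
\end{proof}

For smoother submanifolds this already gives more than negligibility.

\begin{Cor}
If $\Sigma$ has degree $N$ and is of class $\sC^w$, then for every $D$ the set
$\{d_\Sigma=D\}$ is $\sigma$-finite with respect to $\cS_0^D$. In particular,
$\cC_\Sigma$ has Hausdorff dimension at most $N-1$.
\end{Cor}

\begin{proof}
For $s=w$ and $\tau=1$ we have $u_a-(s-1)\tau\le1$, so $\Delta(1)=D$.
\end{proof}

\subsection{The critical exponent}
It remains to choose the parameter $\tau$.

\begin{Lem}\label{l:tau}
Let $s\ge\kappa(n,N,\iota)$ and $1\le b_1\le\cdots\le b_n\le w$. Set $D=\sum_ab_a$,
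assume that $m=N-D>0$, and let $u_a=\min\{b_a+m,w\}$. Then $\Delta(\tau)\le N$ for some
$\tau>0$.
\end{Lem}

\begin{proof}
Set $T=w/s$, $m'=\min\{m,w-1\}$ and $\tau_*=(m'+1)/s\le T$. The differences
$u_a-b_a=\min\{m,w-b_a\}$ are nonincreasing in $a$ and at most $m'$. If $\tau_*\le1$,
then $m'\le s-1$ and $\Delta(1)=D$. We may therefore assume that $\tau_*>1$. For
$\tau\ge\tau_*$ we have $m'-(s-1)\tau\le\tau-1$, and hence
\begin{equation}\label{e:each}
\tau_a-b_a\le\tau-1\quad\text{for all }a.
\end{equation}

Let $j$ be the largest index in $\{1,\ldots,n\}$ such that $jT\le j+w-1$. It exists
because $T\le w$. The defining inequality reads $(j-s)T\le j-1$. It implies
$(j-s)\tau\le j-1$ for $0<\tau\le T$, that is,
\begin{equation}\label{e:A}
(j-1)(\tau-1)\le(s-1)\tau\quad\text{for }0<\tau\le T.
\end{equation}
If $j<n$, then $(j+1)T>j+w$ by maximality. Together with $s\ge\kappa$ and the term of
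index $j+1$ in \eqref{e:kappa}, this gives
\begin{equation}\label{e:B}
j+1>s\qquad\text{and}\qquad(j+1)T+(n-j-1)w\le N.
\end{equation}

\emph{Case 1: $j<n$ and $b_{j+1}\le T$.}
Take $\tau=T$. Since $u_a-(s-1)T\le T$, we have $\tau_a=\max\{T,b_a\}$. This equals $T$
for $a\le j+1$ and is at most $w$ for the other indices. So $\Delta(T)\le N$ by
\eqref{e:B}.

\emph{Case 2: $j=n$ or $b_{j+1}>T$.}
Set $\ell=u_{j+1}-b_{j+1}$ if $j<n$, and $\ell=0$ if $j=n$. Then $\ell\le m$ and
$\ell\le w-T=(s-1)T$. Let $\tau$ be the least number in $[\tau_*,T]$ such that
$(s-1)\tau\ge\ell$. For $a>j$ we have $\tau<b_a$ and $u_a-b_a\le\ell$, so $\tau_a=b_a$.
If $\tau=\tau_*$, then \eqref{e:each} and \eqref{e:A} give
\[
\Delta(\tau)-D\le j(\tau-1)\le s\tau-1=m'\le m.
\]
If $\tau>\tau_*$, then $(s-1)\tau=\ell>0$, and in particular $j<n$. There are two
possibilities. If $\tau_j>\tau$, then $\tau_j-b_j\le\max\{0,m-\ell\}=m-\ell$, and
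\eqref{e:each} and \eqref{e:A} give
\[
\Delta(\tau)-D\le(j-1)(\tau-1)+m-\ell\le m.
\]
If $\tau_j=\tau$, then $\tau_a=\tau$ for all $a\le j$. Since
$b_{j+1}\le w-\ell=w-(s-1)\tau$, we obtain from \eqref{e:B} that
\begin{align*}
\Delta(\tau)&\le(j+1-s)\tau+(n-j)w\\
&\le(j+1-s)T+(n-j)w=(j+1)T+(n-j-1)w\le N.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:area}]
Let $p\in\Sigma$ have degree $D<N$. Apply Proposition~\ref{p:size} with the number
$\tau$ given by Lemma~\ref{l:tau}. If $\Delta(\tau)<N$ we use its first claim, and if
$\Delta(\tau)=N$ we use its second claim. In both cases the points of degree $D$ near
$p$ form an $\cS_0^N$-negligible set. Countably many such sets cover $\cC_\Sigma$, so
$\cS_0^N(\cC_\Sigma)=0$. Corollary~\ref{c:equiv} now gives \eqref{e:area}. It follows
that $\cH^N_0\res\Sigma$ is nonzero and $\sigma$-finite, so $\Sigma$ has dimension $N$.
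\end{proof}

\section{Sharpness of the regularity}

We use the following elementary version of the construction in \cite{Kau}.

\begin{Lem}\label{l:rankone}
Let $j\ge1$ be an integer, $J=2^j$, $s\ge1$ and $0<\vartheta<j/s$. There exist a mapping
$f:\R^j\to\R^J$ of class $\sC^s$, a compact set $K\subset\R^j$ and a probability measure
$\mathfrak m$ on $f(K)$ such that
\begin{enumerate}
\item $\rank Df\le1$ everywhere, $Df=0$ on $K$, and $\der_1f\not\equiv0$;
\item $\mathfrak m(S)\le Ct^\vartheta$ for every Borel set $S$ of Euclidean diameter at
most $t$.
\end{enumerate}
\end{Lem}

\begin{proof}
Set $\nu=2^{-j/\vartheta}<2^{-s}$, and choose $0<\lambda<1/2$ with $\nu<\lambda^s$. Take
disjoint cubes $Q_1,\ldots,Q_J$ of side $\lambda$ in the interior of $Q=[0,1]^j$. Let
$T_i$ be the homothety of ratio $\lambda$ that maps $Q$ onto $Q_i$. Choose smooth
functions $\chi_i$, with disjoint supports in the interior of $Q$, such that $\chi_i=1$
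near $Q_i$. The mapping $h=(\chi_1,\ldots,\chi_J)$ has rank at most one everywhere. For
a word $\mathbf i=(i_1,\ldots,i_l)$ we write
$T_{\mathbf i}=T_{i_1}\circ\cdots\circ T_{i_l}$, and we define
\[
K_l=\bigcup_{|\mathbf i|=l}T_{\mathbf i}(Q),\quad K=\bigcap_{l\ge0}K_l,\quad
h_l=\sum_{|\mathbf i|=l}h\circ T_{\mathbf i}^{-1},\quad f=\sum_{l\ge0}\nu^lh_l.
\]
The terms of $h_l$ have disjoint supports, so $\|D^ch_l\|_\infty\le C_c\lambda^{-lc}$
for all integers $c\ge0$. By interpolation, the $\sC^s$ norm of $h_l$ is at most
$C\lambda^{-ls}$. Hence the series converges in $\sC^s$. The differential $Dh_l$ has
rank at most one and vanishes outside $K_l\sm K_{l+1}$. These sets are pairwise disjoint
and do not meet $K$. Since $f$ is nonzero and compactly supported, (1) follows.

Let $\epsilon_1,\ldots,\epsilon_J$ be the standard basis of $\R^J$. At the point of $K$
with address $(i_1,i_2,\ldots)$, the value of $f$ is
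$\sum_{l\ge0}\nu^l\epsilon_{i_{l+1}}$. If two addresses first differ at place $l+1$, the
corresponding values are at distance at least $c_0\nu^l$, where
$c_0=1-\nu/(1-\nu)>0$. Let $\mathfrak m$ be the image of the uniform product measure on
addresses. A set of diameter less than $c_0\nu^l$ then has measure at most
$J^{-l}=\nu^{l\vartheta}$, which gives (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sharp}]
By \eqref{e:kappa}, there is $j\in\{1,\ldots,n\}$ such that
\[
s<\frac{jw}{M},\qquad\text{where }M=\max\{j+w-1,\ N-(n-j)w\}.
\]
Then $j+w-1\le M<jw$, which forces $j,w\ge2$. Since $w\le N-n+1$, we also have
$n-j\le N-M\le(n-j)w$. We can therefore choose $b_1,\ldots,b_n\in\{1,\ldots,w\}$, not
necessarily in increasing order, with
\[
b_1=1,\qquad b_2+\cdots+b_j=M-w,\qquad b_{j+1}+\cdots+b_n=N-M.
\]
Their sum is $D=N-w+1<N$. Fix $\vartheta$ with $M/w<\vartheta<j/s$, and take $J$, $f$,
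$K$ and $\mathfrak m$ from Lemma~\ref{l:rankone}.

Let $\mathbb F$ be the filiform Carnot group of step $\iota$. Its Lie algebra has a
basis $X,Z_1,\ldots,Z_\iota$, whose only nonzero brackets are $[X,Z_i]=Z_{i+1}$ for
$i<\iota$. Here $X$ has degree one and $Z_i$ has degree $i$. The product
$\G=\mathbb F^{n+J}$ is a Carnot group of step $\iota$. For $a\le n$ let $E_a$ be the
vector $Z_{b_a}$ of the $a$-th factor. For $i\le J$ let $E'_i$ be the vector $Z_w$ of
the $(n+i)$-th factor. These vectors span a commutative homogeneous subgroup
$\mathbb A$, which we identify with $\R^j\times\R^{n-j}\times\R^J$. Along $\mathbb A$,
the corresponding left invariant fields are the coordinate fields. We define
\[
\Sigma=\{(x,y,f(x)):\ x\in\R^j,\ y\in\R^{n-j}\}\subset\mathbb A.
\]

Since $\der_af\wedge\der_cf=0$ for all $a,c$, a tangent $n$-vector of $\Sigma$ is
\[
E_1\wedge\cdots\wedge E_n+\sum_{a=1}^j
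E_1\wedge\cdots\wedge E_{a-1}\wedge\der_af\wedge E_{a+1}\wedge\cdots\wedge E_n.
\]
Different terms involve different basis $n$-vectors, so there is no cancellation. The
first term has degree $D$. When it is nonzero, the term of index $a$ has degree
$D-b_a+w\le N$, with equality for $a=1$. By Lemma~\ref{l:rankone}(1), $\Sigma$ has
degree $N$, and $\cC_\Sigma$ contains all points with $x\in K$.

Let $\Pi(x,y,z)=(y,z)$. Then $\Pi(\cC_\Sigma)$ contains $[0,1]^{n-j}\times f(K)$, which
has measure one with respect to $\cL^{n-j}\times\mathfrak m$. Let $S\subset\mathbb A$ be
a compact set of $d$-diameter $r$. As $\mathbb A$ is commutative, a coordinate of degree
$b$ has oscillation at most $Cr^b$ on $S$. Therefore
\[
(\cL^{n-j}\times\mathfrak m)(\Pi(S))\le Cr^{b_{j+1}+\cdots+b_n}\,r^{w\vartheta}
=Cr^{N-M+w\vartheta}.
\]
Summing over any covering of $\cC_\Sigma$, we get
$\cH_0^{N-M+w\vartheta}(\cC_\Sigma)>0$. Since $w\vartheta>M$, the proof is complete.
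\end{proof}

\section{Equiregular sub-Riemannian manifolds}

Let $M$ be a smooth connected manifold with a smooth bracket generating distribution
$\cD^1$. We assume that it is equiregular, that is, its brackets of length at most $j$
span a subbundle $\cD^j$ for every $j$. The step $\iota$ is the least integer with
$\cD^\iota=TM$. We fix a Riemannian metric $g$ and let $d$ be the Carnot--Carath\'eodory
distance of its restriction to $\cD^1$.

Locally we choose a smooth orthonormal frame $(X_1,\ldots,X_q)$ such that $X_i$ lies in
the orthogonal complement of $\cD^{d_i-1}$ in $\cD^{d_i}$, where $\cD^0=0$ and
$d_1\le\cdots\le d_q$. With this frame and with $e_i=X_i(p)$, the formulas of
Section~\ref{s:notions} define $d_\Sigma$, $\mu_\Sigma$ and $A_p\Sigma\subset T_pM$. In
the coordinates $x\mapsto\exp(\sum_ix_iX_i)(p)$ we set
$\delta_rx=(r^{d_1}x_1,\ldots,r^{d_q}x_q)$. We recall three standard facts. See
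\cite{Bel,DM} for the first two and \cite{NSW} for the third.
\begin{itemize}
\item[(R1)] As $r\to0^+$, the fields $X_i^r=r^{d_i}(\delta_{1/r})_*X_i$ converge locally
uniformly to the left invariant fields $\widehat X_i$ of a Carnot group
$\G_p\simeq T_pM$, written in exponential coordinates, with $\widehat X_i(0)=e_i$.
\item[(R2)] The distances $r^{-1}d(\delta_rx,\delta_ry)$ converge locally uniformly to
the Carnot--Carath\'eodory distance $\hat d_p$ of $\G_p$. Near the origin, $d(0,x)$ is
comparable to $\max_i|x_i|^{1/d_i}$.
\item[(R3)] Locally uniformly in $M$ and for small $r$, a Lipschitz curve
$\gamma:[0,1]\to M$ with $|\xi_i(\dot\gamma)|\le r^{d_i}$ a.e.\ for all $i$ has
endpoints at distance at most $Cr$.
\end{itemize}

\begin{The}\label{t:manifold}
Let $\Sigma\subset M$ be an $n$-dimensional $C^1$ submanifold of degree $N$. For every
$p\in\cM_\Sigma$, the space $A_p\Sigma$ is a homogeneous subgroup of $\G_p$, and the two
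Federer densities of $\mu_\Sigma$ at $p$ are $\beta_{\hat d_p}(A_p\Sigma)$ and
$\beta^*_{\hat d_p}(A_p\Sigma)$. If $\Sigma$ is of class $\sC^s$ with
$s\ge\kappa(n,N,\iota)$, then $\cS_0^N(\cC_\Sigma)=0$, and for every Borel set
$B\subset\Sigma$ we have
\[
\mu_\Sigma(B)=\int_B\beta_{\hat d_p}(A_p\Sigma)\,d\cS_0^N(p)
=\int_B\beta^*_{\hat d_p}(A_p\Sigma)\,d\cH_0^N(p).
\]
\end{The}

\begin{proof}
Lemma~\ref{l:frame} uses only linear algebra, and \eqref{e:adapted} is obtained by a
constant orthogonal change of frame in each layer. In the proof of
Theorem~\ref{t:blowup}, formula \eqref{e:Yr} holds with the fields $X_i^r$ in place of
the $X_i$. By (R1), \eqref{e:planes} holds with $\widehat X_{i_a}$ in place of
$X_{i_a}$. The rest of that proof applies in $\G_p$. It shows that $A_p\Sigma$ is a
subgroup, and that the measures $\mu_r(S)=r^{-N}\mu_\Sigma(\delta_rS)$ converge weakly
to $\mu_0=\cH^n_{|\cdot|}\res A_p\Sigma$.

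We turn to the densities. Let $S_i$ be closed sets containing $p$, with diameters
$2r_i\to0$. By (R2), a subsequence of $\delta_{1/r_i}S_i$ converges to a compact set of
$\hat d_p$-diameter two containing $0$. If instead the $S_i$ are closed balls containing
$p$ with diameters tending to zero, let $r_i$ denote their radii. These tend to zero
because $d$ is a length distance. By (R2), a subsequence of the rescaled centers
converges to a point $z$ with $\hat d_p(0,z)\le1$. For every $\ep>0$, the sets
$\delta_{1/r_i}S_i$ eventually lie between the $\hat d_p$-balls of center $z$ and radii
$1-\ep$ and $1+\ep$. In particular $\diam S_i/(2r_i)\to1$. In both cases the upper bound
for the density follows from weak convergence, as in the proof of
Theorem~\ref{t:upper}.

For the lower bound on $\theta^N$, let $\hat d_p(0,z)\le1$ and test with the $d$-balls of
center $\delta_rz$ and radius $(1+2\ep)r$. For small $r$ they contain the image under
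$\delta_r$ of the $\hat d_p$-ball of center $z$ and radius $1+\ep$. For $\fs^N$, test
with the sets $\delta_rS'$ from the proof of Theorem~\ref{t:upper}. Their $d$-diameter
is at most $(2+2\ep+o(1))r$. Weak convergence gives both lower bounds as $\ep\to0$.

In a length space the diameter of a ball is a $2$-Lipschitz function of its radius. So
Theorem~\ref{t:federer} applies and gives the formula for $B\subset\cM_\Sigma$. Finally,
the proof of negligibility in Sections~\ref{s:cover} and~\ref{s:negl} uses the group
only through Lemma~\ref{l:curve}, and only locally and for small $r$. In this form the
lemma follows from (R3), after reparametrizing the curve with constant speed in the
metric $\sum_ir^{-2d_i}\xi_i^2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bal} Z.~M. Balogh,
\emph{Size of characteristic sets and functions with prescribed gradient},
J. Reine Angew. Math. \textbf{564} (2003), 63--83.

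\bibitem{Bat} S.~M. Bates,
\emph{Toward a precise smoothness hypothesis in Sard's theorem},
Proc. Amer. Math. Soc. \textbf{117} (1993), 279--283.

\bibitem{Bel} A. Bella\"iche,
\emph{The tangent space in sub-Riemannian geometry},
in Sub-Riemannian Geometry, Progr. Math. \textbf{144}, Birkh\"auser, 1996, 1--78.

\bibitem{CEM} F. Corni, F. Essebei and V. Magnani,
\emph{A minimal regularity for the area formula in the Engel group},
arXiv:2602.00346 (2026).

\bibitem{DM} S. Don and V. Magnani,
\emph{Surface measure on, and the local geometry of, sub-Riemannian manifolds},
Calc. Var. Partial Differential Equations \textbf{62} (2023); arXiv:2302.00040.

\bibitem{vdD} L. van den Dries,
\emph{Tame Topology and O-minimal Structures},
London Math. Soc. Lecture Note Ser. \textbf{248}, Cambridge Univ. Press, 1998.

\bibitem{Fed} H. Federer, \emph{Geometric Measure Theory}, Springer, 1969.

\bibitem{GJ} R. Ghezzi and F. Jean,
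\emph{Hausdorff measures and dimensions in non equiregular sub-Riemannian manifolds},
arXiv:1301.3682 (2013).

\bibitem{Gro} M. Gromov,
\emph{Carnot--Carath\'eodory spaces seen from within},
in Sub-Riemannian Geometry, Progr. Math. \textbf{144}, Birkh\"auser, 1996, 79--323.

\bibitem{Kau} R. Kaufman,
\emph{A singular map of a cube onto a square},
J. Differential Geom. \textbf{14} (1979), 593--594.

\bibitem{KM} R. Korte and V. Magnani,
\emph{Measure of curves in graded groups},
Illinois J. Math. \textbf{56} (2012), 353--366.

\bibitem{LM} E. Le Donne and V. Magnani,
\emph{Measure of submanifolds in the Engel group},
Rev. Mat. Iberoam. \textbf{26} (2010), 333--346.

\bibitem{Mag06} V. Magnani,
\emph{Characteristic points, rectifiability and perimeter measure on stratified groups},
J. Eur. Math. Soc. \textbf{8} (2006), 585--609.

\bibitem{Mag10} V. Magnani,
\emph{Blow-up estimates at horizontal points and applications},
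J. Geom. Anal. \textbf{20} (2010), 705--722.

\bibitem{Mag15} V. Magnani,
\emph{On a measure-theoretic area formula},
Proc. Roy. Soc. Edinburgh Sect. A \textbf{145} (2015), 885--891.

\bibitem{Mag19} V. Magnani,
\emph{Towards a theory of area in homogeneous groups},
Calc. Var. Partial Differential Equations \textbf{58} (2019), no.~3; arXiv:1810.08094.

\bibitem{MTV} V. Magnani, J.~T. Tyson and D. Vittone,
\emph{On transversal submanifolds and their measure},
J. Anal. Math. \textbf{125} (2015), 319--351.

\bibitem{MV} V. Magnani and D. Vittone,
\emph{An intrinsic measure for submanifolds in stratified groups},
J. Reine Angew. Math. \textbf{619} (2008), 203--232.

\bibitem{Mor} C.~G. Moreira,
\emph{Hausdorff measures and the Morse--Sard theorem},
Publ. Mat. \textbf{45} (2001), 149--162.

\bibitem{NSW} A. Nagel, E.~M. Stein and S. Wainger,
\emph{Balls and metrics defined by vector fields I: Basic properties},
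Acta Math. \textbf{155} (1985), 103--147.

\bibitem{Yom} Y. Yomdin,
\emph{The geometry of critical and near-critical values of differentiable mappings},
Math. Ann. \textbf{264} (1983), 495--515.

\bibitem{YC} Y. Yomdin and G. Comte,
\emph{Tame Geometry with Application in Smooth Analysis},
Lecture Notes in Math. \textbf{1834}, Springer, 2004.

\end{thebibliography}

\end{document}
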